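# A sharp genus bound for characteristic surfaces in smooth 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a characteristic surface $\Sigma$ in any closed oriented smooth 4-manifold $X$ has genus at least $|\Sigma^2|/4-C(X)$. The coefficient $1/4$ is optimal, and is twice the best one previously known. This determines the minimal genus of every primitive class in $m\mathbb{CP}^2\#n\overline{\mathbb{CP}}^2$, for $m,n\ge2$, up to a bounded error, and exactly when $m,n\in\{2,3\}$.

## 1. Introduction

Manifolds and surfaces are smooth, connected and oriented. Write $g_{\min}(\xi)$ for the least genus of a closed embedded surface representing $\xi\in H_2(X;\mathbb Z)$. A class or surface is *characteristic* if it is dual to $w_2(X)$. For such a class put
$$k=\frac{\xi^2-\sigma(X)}8\in\mathbb Z .$$

### Previous results

The manifolds $X_{m,n}=m\mathbb{CP}^2\#n\overline{\mathbb{CP}}^2$ with $m,n\geq2$ are the basic test case for the minimal genus problem when the Seiberg–Witten invariants vanish. Strle [St] and Konno [Ko] proved adjunction inequalities there for at least one member of a suitable configuration of surfaces. Konno also bounds the genus of a single surface, provided that it avoids certain auxiliary surfaces.

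Wall [W1, W2] showed that every primitive non-characteristic class in these manifolds is represented by a sphere. Among primitive classes, only the characteristic ones remain.

For characteristic classes in general 4-manifolds, the best known bounds are due to Yasuhara [Ya], Acosta [Ac] and Hamilton [Ha]; see the overview in [DL, §2]. Combined with the 10/8 theorem, they have the form
$$g\ \ge\ k-b^+(X)+O(1),$$
so they grow like $\xi^2/8$. Even the 11/8 conjecture, inserted in Hamilton's branched cover argument, gives only $3\xi^2/16$. The known constructions have genus about $2k$, which grows like $\xi^2/4$ [DL, §3.1].

### New results

We close this gap.

**Theorem A.** *Let $\Sigma$ be a characteristic surface of genus $g$ in a closed 4-manifold $X$ with $b^+=b^+(X)\ge1$.*

1. *We have*
$$g\ \ge\ 2(k-b^+)+1=\frac{\Sigma^2-\sigma(X)}4-2b^++1 .$$
2. *If $b^+\le9$, $\Sigma^2\ge0$ and $[\Sigma]$ is not torsion, then*
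$$g\ \ge\ 2k-b^+-\Big\lfloor\frac{b^+-1}3\Big\rfloor .$$

There is no hypothesis on $\pi_1(X)$, on gauge-theoretic invariants, or on other surfaces. Using both orientations, we get $g\ge|\Sigma^2|/4-\frac94b_2(X)$ in every closed 4-manifold.

**Theorem B.** *Let $m,n\ge2$, and let $\xi\in H_2(X_{m,n};\mathbb Z)$ be primitive and characteristic.*

1. *If $k\ge0$, which can be arranged by reversing orientation, then*
$$2k-2m+1\le g_{\min}(\xi)\le 2k.$$
*In particular $g_{\min}(\xi)=|\xi^2|/4+O(m+n)$.*
2. *Let $m\le9$ and $s=\lfloor(m-1)/3\rfloor$. Suppose that $n\ge19s+2$ and $\xi^2\ge0$. Then*
$$g_{\min}(\xi)=\max\{2k-m-s,\ \bar k\},$$
*where $\bar k\in\{0,1\}$ is the residue of $k$ modulo 2.*

For $m,n\in\{2,3\}$, part 2 applies in both orientations. With Wall's theorem, it gives the minimal genus of every primitive class.

Theorem A also applies to definite manifolds. For example, in $\mathbb{CP}^2\#\mathbb{CP}^2$ it gives $g_{\min}(x,y)\ge(x^2+y^2-10)/4$ for odd $x,y$.

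Removing the restriction $b^+\le9$ from Theorem A(2) would prove the 11/8 conjecture: apply it to a cubic in $M\#\mathbb{CP}^2$ with $M$ spin.

Both theorems follow from a statement about spin manifolds with boundary. Put $Q(p)=3p$ for $p=1,2,3$, and $Q(p)=2p+1$ for $p\ge4$.

**Theorem C.** *Let $W$ be a compact spin 4-manifold with $b_1(W)=0$ and boundary $Y=S^1\times\Sigma$, where $\Sigma$ has genus $g$. Suppose the spin structure is non-bounding on the $S^1$ factor. Put $k=-\sigma(W)/8$. Then for every integer $p\ge1$,*
$$b^+(W)+\max\{0,\ g-2k+4p\}\ \ge\ Q(p).$$

### The method

As in [Ko], we stretch a neck $S^1\times\Sigma$. We then discard the neighbourhood of $\Sigma$ and impose a $\mathrm{Pin}(2)$-invariant boundary condition on which the Chern–Simons–Dirac functional is nonnegative.

The difficulty is that the boundary Dirac operator acquires a kernel along the theta divisor of $\Sigma$. Since $b_1(W)=0$, we can work on the universal cover $\mathbb C^g$ of the Jacobian. There the theta divisor is Stein, so its cohomological dimension is at most $g-1$, although its real dimension is $2g-2$. This is the source of the factor two.

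The universal cover of the Picard torus is also used in [KLS], and §4 begins with a variant of the spectral sections of [MP]. A term $g/2$ appears in Frøyshov's inequality [Fr], which concerns $b^+=1$.

We use one result from equivariant homotopy theory. Let $G=\mathrm{Pin}(2)=U(1)\cup jU(1)$, and let $\mathbb H$ and $\tilde{\mathbb R}$ be its quaternionic and sign representations.

**Theorem F** (Furuta [Fu]; for $p=2,3$ see [HLSX]). *Let $p\ge1$. Suppose there is a $G$-map of unit spheres*
$$S(\mathbb H^{u+p}\oplus\tilde{\mathbb R}^{v})\to S(\mathbb H^{u}\oplus\tilde{\mathbb R}^{v+q})$$
*which on $U(1)$-fixed sets is induced by a linear injection. Then $q\ge Q(p)$.*

Such a map gives a Furuta–Mahowald class of level $(p,q)$ in the sense of [HLSX]. Indeed, $G$ acts freely off the $U(1)$-fixed set, so for dimension reasons the restriction to $S(\mathbb H^u\oplus\tilde{\mathbb R}^v)$ is equivariantly homotopic to the linear inclusion.

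## 2. Deduction of Theorems A and B

**Proof of Theorem A.** First suppose that $\Sigma^2\ge0$ and $[\Sigma]$ is not torsion. Blow up $\Sigma^2$ points of $\Sigma$. The proper transform is characteristic, non-torsion and of square zero, and $g,k,b^+$ are unchanged. Its exterior has a spin structure that does not extend over a meridian disc.

Do spin surgeries on loops in the exterior representing a basis of $H_1(X;\mathbb Q)$. This preserves rational second homology and its intersection form. Call the resulting exterior $W$. The meridian is rationally null-homologous because $[\Sigma]$ is not torsion. Hence
$$b_1(W)=0,\qquad b^+(W)=b^+-1,\qquad\sigma(W)=-8k .$$
If $Q(p)\ge b^+$, the maximum in Theorem C must be positive. Therefore
$$g\ \ge\ 2k-4p+Q(p)-b^++1\qquad\text{whenever }Q(p)\ge b^+. \tag{1}$$
Taking $p=\lfloor(b^+-1)/3\rfloor+1$ proves part 2.

For arbitrary $\Sigma$, take the connected sum of $(X,\Sigma)$ with a curve of bidegree $(2,2l)$ in $S^2\times S^2$. This curve has genus $2l-1$ and square $8l$. The sum has positive square for large $l$. The operation lowers $g-2k$ by one and raises $b^+$ by one. Apply (1) with $p=\lceil b^+/2\rceil$ and use $Q(p)\ge2p+1$:
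$$g\ge2k-2p-b^++2\ge2k-2b^++1.\qquad\square$$

**Proof of Theorem B.** The lower bounds follow from Theorem A and the Kervaire–Milnor theorem [KeM], which says that $k$ is even for a characteristic sphere.

For $m,n\ge2$, diffeomorphisms of $X_{m,n}$ act transitively on primitive characteristic classes of a given square [W1, W2]. So it suffices to construct one surface for each $k$. We take connected sums of the following characteristic pairs. Both $k$ and the genus are additive.

| Pair | $k$ | Genus |
|---|---|---|
| A line in $\mathbb{CP}^2$ or $\overline{\mathbb{CP}}^2$ | $0$ | $0$ |
| A cubic in $\mathbb{CP}^2$ | $1$ | $1$ |
| A $(2,2l)$ curve in $S^2\times S^2$, $l\geq1$ | $l$ | $2l-1$ |
| An unknotted sphere in $K3$ | $2$ | $0$ |
| The torus in $X_{3,1}$ described below | $2$ | $1$ |

For the last pair, orient the hexagon of $(-1)$-curves in $X_{1,3}$ alternately and smooth its six nodes. This gives a torus in the class $(3,-3,-3,-3)$, of square $-18$. Then reverse the ambient orientation.

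We use the diffeomorphisms $(S^2\times S^2)\#\overline{\mathbb{CP}}^2\cong X_{1,2}$ and $K3\#\mathbb{CP}^2\cong X_{4,19}$ [GS]. In each construction, all unspecified summands carry lines. There is always at least one such summand, so the class is primitive.

For part 1, use one $(2,2k)$ curve, or only lines if $k=0$.

For part 2, use $s$ copies of $K3$, and put $m'=m-3s\in\{1,2,3\}$ and $k'=k-2s$. Since $8k\ge n-m\ge16s-1$, we have $k'\ge0$. There are three cases.

- If $k'\ge m'$, use $m'-1$ cubics and a $(2,2l)$ curve with $l=k'-m'+1$. The genus is $2k'-m'$.
- If $k'\le1$, use $k'$ cubics.
- If $(m',k')=(3,2)$, use the torus in $X_{3,1}$.

In each case the genus is $\max\{2k'-m',\bar k\}=\max\{2k-m-s,\bar k\}$. $\square$

The rest of the paper proves Theorem C.

## 3. Solutions on a long neck

Give $Y$ a product metric, with $S^1$ of length $2\pi$. Give $W$ a metric that is cylindrical near $Y$, and put $W_T=W\cup([0,T]\times Y)$.

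We follow the conventions of [KM, §4]. A spin$^c$ connection is written as the spin connection plus an imaginary 1-form $a$. The Seiberg–Witten equations are
$$d^+a=\tau^+(\Phi),\qquad D_a^+\Phi=0, \tag{2}$$
where $\tau^+(\Phi)=\rho^{-1}(\Phi\Phi^*)_0$. They are $G$-equivariant, with $j$ acting by $-1$ on forms.

On $Y$, the Chern–Simons–Dirac functional and its gradient are
$$\mathcal L(a,\phi)=\tfrac12\langle *da,a\rangle+\tfrac12\langle D_a\phi,\phi\rangle,\qquad \nabla\mathcal L=(*da+\tau(\phi),\ D_a\phi),$$
with $\tau(\phi)=\rho^{-1}(\phi\phi^*)_0$. Since $c_1=0$, the functional is invariant under all gauge transformations. Put $\gamma=\|\nabla\mathcal L\|_{L^2}$. Let $\mathcal H$ be the space of imaginary harmonic 1-forms on $Y$, with the $L^2$ norm.

**Lemma 1.** *For each $M$ there is a constant $C$ such that $|\mathcal L(a,\phi)|\le C\gamma^{3/2}$ whenever $\sup|\phi|\le M$ and $\gamma\le1$.*

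*Proof.* We first show that
$$\|\phi\|_{L^4}^2\le C\gamma. \tag{3}$$
Otherwise there are $(a_n,\phi_n)$ with $\gamma_n/\lambda_n\to0$, where $\lambda_n=\|\phi_n\|_{L^4}^2>0$. We may assume $\lambda_n\to\lambda\in[0,\infty)$. Put $\psi_n=\lambda_n^{-1/2}\phi_n$. Then, in $L^2$,
$$D_{a_n}\psi_n\to0,\qquad \lambda_n^{-1}{*da_n}+\tau(\psi_n)\to0 .$$

Choose gauges in which $a_n$ is coclosed with bounded harmonic part. Then $a_n$ is bounded in $L^2_1$. So is $\psi_n$, because
$$\|\psi_n\|_{L^2_1}\le C(1+\|a_n\|_{L^4}\|\psi_n\|_{L^4}).$$
A subsequence converges weakly in $L^2_1$ and strongly in $L^4$. The limit $(a,\psi)$ is smooth by elliptic regularity, and satisfies
$$\|\psi\|_{L^4}=1,\qquad D_a\psi=0,\qquad *da+\lambda\tau(\psi)=0,\qquad\tau(\psi)\perp\mathcal H .$$

Pull back to the Kähler surface $S^1\times Y=T^2\times\Sigma$, and write
$$\psi=(\alpha,\beta)\in\Omega^0(K^{1/2})\oplus\Omega^{0,2}(K^{1/2}).$$
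The connection is integrable, and $\alpha$ and $\bar\beta$ are holomorphic. For $\lambda>0$ this is Witten's description of solutions of (2) on a Kähler surface [Wi, §4], applied to $(a,\sqrt\lambda\,\psi)$. For $\lambda=0$ it follows from $\bar\partial_a^2=0$ and $\bar\partial_a\alpha+\bar\partial_a^*\beta=0$.

The condition $\tau(\psi)\perp\mathcal H$ says that $\tau^+(\psi)$ is orthogonal to all harmonic self-dual forms. Its $(2,0)$ part is a nonzero constant times the holomorphic form $\alpha\bar\beta$. Thus $\alpha\bar\beta=0$, and one of $\alpha,\beta$ vanishes identically. Pairing with the Kähler form gives $\|\alpha\|_{L^2}=\|\beta\|_{L^2}$. Hence $\psi=0$. This contradiction proves (3).

By (3), $\|da\|_{L^2}\le C\gamma$. Therefore
$$|\mathcal L|\le C\|da\|_{L^2}^2+\gamma\|\phi\|_{L^2}\le C\gamma^{3/2}.\qquad\square$$

For a solution of (2) on $W_T$, let $f(t)$ and $\gamma(t)$ be the values of $\mathcal L$ and $\gamma$ on $\{t\}\times Y$. Let $b(t)\in\mathcal H$ be the harmonic part of the restriction of $a$ to this slice.

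**Lemma 2.** *There are constants $M,R,C$ with the following property. For all large $T$, every solution on $W_T$ with $f(T)\ge0$ and $|\Phi|\le1$ on $\partial W_T$ satisfies*
$$\sup|\Phi|\le M,\qquad |b(T)|<R,\qquad f(T)\le f(T-2)\le CT^{-3/4}.$$

*Proof.* The first bound is the usual maximum principle. At an interior maximum, $|\Phi|^2$ is bounded in terms of the scalar curvature, which is bounded independently of $T$.

The energy identity [KM, §4.5] on the fixed manifold $W$ gives
$$\|da\|^2_{L^2(W)}+2f(0)\le\frac1{16}\int_W\mathrm{scal}^2 .$$
In temporal gauge the solution on the neck is a downward gradient flow line. Passing to this gauge does not change $b(t)$. Hence
$$f'=-\gamma^2,\qquad |b'|\le\gamma.$$
In particular $f\ge0$, so both $f(0)$ and $\|da\|_{L^2(W)}$ are bounded.

Since $H^3(W,Y;\mathbb R)\cong H_1(W;\mathbb R)=0$, each harmonic 2-form $\omega$ on $Y$ extends to a closed form $\tilde\omega$ on $W$. The identity $\int_Ya\wedge\omega=\int_Wda\wedge\tilde\omega$ then bounds $b(0)$.

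Next we bound the length of the path.

- Where $\gamma\ge1$, we have $\gamma\le-f'$.
- Where $\gamma\le1$ and $f>0$, Lemma 1 gives $\gamma\le C\gamma^2f^{-2/3}=-3C(f^{1/3})'$.
- Once $f$ reaches zero, it stays zero and $\gamma=0$.

Thus $\int_0^T\gamma\le f(0)+3Cf(0)^{1/3}$. This bounds $b(T)$ independently of $T$.

Finally, some $t\le T-2$ has $\gamma(t)^2\le f(0)/(T-2)$. Lemma 1 gives $f(T-2)\le f(t)\le CT^{-3/4}$. $\square$

## 4. The boundary condition

Let $B\subset\mathcal H$ be the closed ball of radius $R$. Let $\mathcal S$ be the space of $L^2_{9/2}$ spinors on $Y$, with norm defined using $D_0$. For $b\in B$, write $\mathcal S_b^{I}$ for the spectral subspace of $D_b$ corresponding to an interval $I$. The group $G$ acts on $B\times\mathcal S$, with $j(b,\phi)=(-b,j\phi)$.

We want to impose $\phi\in\mathcal S_b^{\ge\mu}$ for some $\mu>0$. These subspaces jump as $b$ varies. This section describes the condition by continuous equivariant equations and counts the equations needed.

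### 4.1 The jumping loci

Identify $\mathcal H=\mathbb R\times H^{0,1}(\Sigma)=\mathbb R\times\mathbb C^g$, and write $b=(\theta,z)$. Let $L_z$ be the spin line bundle of $\Sigma$ twisted by $z$. It has degree $g-1$, so $h^0(L_z)=h^1(L_z)$.

On the $n$-th Fourier mode along $S^1$, where $n\in\mathbb Z$, we have
$$D_b=(n+\theta)\Gamma+D^\Sigma_z.$$
Here $\Gamma$ is the chirality operator of $\Sigma$, which anticommutes with $D_z^\Sigma$. It follows that the spectrum of $D_b$ is symmetric about zero, with multiplicities. It also follows that $\dim_{\mathbb C}\ker D_b=2h(b)$, where
$$h(b)=\begin{cases}h^0(L_z)&\theta\in\mathbb Z,\\0&\theta\notin\mathbb Z.\end{cases}$$
For $i\ge0$ put $Z_i=\{b\in B:h(b)\ge i+1\}$. Cohomology in this section is Čech cohomology.

**Lemma 3.** *For every abelian group $A$, we have $H^d(Z_i;A)=0$ when $d>g-1-2i$.*

*Proof.* The Brill–Noether locus
$$\{L\in\mathrm{Pic}^{g-1}(\Sigma):h^0(L)\ge i+1\}$$
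has complex dimension at most $g-1-2i$, and is empty if this number is negative. For $i=0$ it is the theta divisor. For $i>0$ these are the theorems of Martens and Clifford [ACGH, IV.5 and III.1].

Its preimage $\Theta_i\subset\mathbb C^g$ is a closed analytic set, so its intersection with an open ball is Stein. By Hamm's theorem [Hm], a Stein space of complex dimension $e$ has the homotopy type of a CW complex of dimension at most $e$. Continuity of Čech cohomology gives the asserted vanishing for the intersection of $\Theta_i$ with a closed ball. The set $Z_i$ is a finite disjoint union of such intersections, indexed by integer values of $\theta$. $\square$

### 4.2 Reduction to finite dimensions

We use a standard fact from pseudodifferential calculus. Let $\chi$ be smooth, equal to $1$ near $-\infty$ and to $0$ near $+\infty$. Then $\chi(D_b)$ has order zero. It differs from the negative spectral projection of $D_0$ by an operator of order $-1$ that depends continuously on $b$.

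Fix such a $\chi$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $\Lambda\ge2$ let $\Pi$ be the spectral projection onto $\mathcal S_0^{<-\Lambda}$. Define
$$P_b=\Pi\,\chi(D_b):\mathcal S\to\operatorname{im}\Pi .$$
Then $P_b-\Pi=\Pi(\chi(D_b)-\chi(D_0))$ is compact. Since $B$ is compact and $\Pi\to0$ strongly as $\Lambda\to\infty$, we can take $\Lambda$ so large that $\|P_b-\Pi\|<\frac12$ on $B$. Then $P_b$ is surjective.

For $\nu\ge0$ put
$$F_b^\nu=\ker P_b\cap\mathcal S_b^{\le\nu}.$$
The map $P_b:\mathcal S_b^{\le\nu}\to\operatorname{im}\Pi$ is Fredholm. It is surjective because $P_b$ kills $\mathcal S_b^{>\nu}$. So the spaces $F_b^\nu$ form a finite-rank vector bundle near any $b$ for which $\nu$ is not an eigenvalue of $D_b$.

We claim that
$$\dim_{\mathbb C}F_b^0=N+h(b),\qquad\text{where }N=\dim_{\mathbb C}\mathcal S_0^{[-\Lambda,0]}-h(0). \tag{4}$$
Given $b_0$, choose $\nu>0$ smaller than the least positive eigenvalue of $D_{b_0}$. For $b$ near $b_0$,
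$$\dim F_b^0+\dim\mathcal S_b^{(0,\nu]}=\dim F^0_{b_0},\qquad h(b)+\dim\mathcal S_b^{(0,\nu]}=h(b_0).$$
The second equality uses the symmetry of the spectrum. Thus $\dim F_b^0-h(b)$ is locally constant, and evaluating at $b=0$ proves (4).

By increasing $\Lambda$ we may make $N$ as large as we wish. We assume $N\ge2$.

### 4.3 The key proposition

**Proposition 4.** *Let $E$ be a finite-dimensional real representation of $G$ with $\dim E\ge2N+g$. There exist $\mu>0$ and a continuous $G$-map $\Psi:B\times\mathcal S\to E$, bounded on bounded sets, such that*
$$P_b\phi=0\ \text{ and }\ \Psi(b,\phi)=0\quad\Longleftrightarrow\quad\phi\in\mathcal S_b^{\ge\mu}.$$

*Proof.* For $\nu\ge0$ let
$$\mathcal N_\nu=\{(b,v):b\in B,\ v\in F_b^\nu,\ \|v\|=1\}.$$
Locally over $B$, this is a closed subset of the sphere bundle of $F^{\nu'}$ for a suitable $\nu'>\nu$. It is therefore a compact metric space of finite dimension. The group $G$ acts freely on it.

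*Step 1: $H^d(\mathcal N_0/U(1);A)=0$ for all $d\ge2N+g$ and all abelian groups $A$.*

By (4), the proper map $\pi:\mathcal N_0/U(1)\to B$ has fibres $\mathbb{CP}^{N+h(b)-1}$. Their cohomology is generated by the powers of one global class, the first Chern class of the circle bundle $\mathcal N_0$. Proper base change shows that the odd direct images vanish, and that $R^{2l}\pi_*A$ is the constant sheaf $A$ on

- all of $B$, if $l<N$;
- the closed set $Z_i$, if $l=N+i$ with $i\geq0$.

In the Leray spectral sequence, rows of the first kind contribute only in total degree at most $2N-2$. By Lemma 3, rows of the second kind contribute only in total degree at most
$$2(N+i)+(g-1-2i)=2N+g-1 .$$

*Step 2: the same vanishing holds for $\mathcal N_0/G$, with local coefficients in any $\mathbb Z[G/U(1)]$-module.*

Let $d$ be the largest degree in which some such module $A$ has nonzero cohomology. This degree is finite because the space has finite dimension. By maximality, the surjection $\mathbb Z[G/U(1)]\otimes A\to A$ induces a surjection
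$$H^d(\mathcal N_0/U(1);A)\to H^d(\mathcal N_0/G;A).$$
Step 1 gives $d<2N+g$.

*Step 3: construction of $\Psi$.*

The obstructions to a section of the sphere bundle $\mathcal N_0\times_GS(E)\to\mathcal N_0/G$ lie in
$$H^{d}\big(\mathcal N_0/G;\ \pi_{d-1}S(E)\big),\qquad d\ge\dim E.$$
Here obstruction theory is applied to a finite-dimensional compact metric space in the usual way, through nerves of open covers. These groups vanish by Step 2. So there is a $G$-map $\psi:\mathcal N_0\to S(E)$.

By Tietze's theorem and averaging, extend it to a bounded continuous $G$-map $\psi:B\times\mathcal S\to E$. The compact sets $\mathcal N_\nu$ decrease to $\mathcal N_0$ as $\nu\downarrow0$. Hence $\psi$ has no zero on $\mathcal N_\mu$ for some $\mu>0$.

Choose a smooth function $\chi_\mu$ that equals $1$ on $(-\infty,0]$, is positive on $(0,\mu)$, and vanishes on $[\mu,\infty)$. Define
$$v=\chi_\mu(D_b)\phi,\qquad\Psi(b,\phi)=\|v\|\,\psi(b,v/\|v\|),$$
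with $\Psi=0$ when $v=0$. Note that $v=0$ exactly when $\phi\in\mathcal S_b^{\ge\mu}$. In that case both $P_b\phi$ and $\Psi(b,\phi)$ vanish.

Conversely, suppose $P_b\phi=0$ and $v\neq0$. Since $\chi\chi_\mu=\chi$, we have $P_bv=0$. Thus $(b,v/\|v\|)\in\mathcal N_\mu$, and so $\Psi(b,\phi)\ne0$. $\square$

## 5. Proof of Theorem C

Fix $p\ge1$ and put $r=\max\{0,g-2k+4p\}$.

### 5.1 The linear problem

Let $\mathcal V^+$ be the positive spectral subspace of $*d$ on imaginary coclosed 1-forms on $Y$. Define
$$\mathcal A=\{a\in L^2_5(W_T;i\Lambda^1):\ d^*a=0,\ \ a|_{\partial W_T}\in\mathcal H\oplus\mathcal V^+\},$$
where restriction means pullback. For $(a,\Phi)\in\mathcal X:=\mathcal A\oplus L^2_5(W_T;S^+)$, write the boundary value as $(b+a',\phi)$, with $b\in\mathcal H$ and $a'\in\mathcal V^+$.

*Forms.* Khandhawit [Kh, §3] considers coclosed forms with coclosed boundary value. On this space, $d^+$ together with the nonpositive spectral projection of the boundary value is Fredholm, of index $b_1(W)-b^+(W)-b_1(Y)$. We leave the harmonic part free, which raises the index by $b_1(Y)$. So $d^+$ has index $-b^+(W)$ on $\mathcal A$.

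It is also injective. If $d^+a=0$, Stokes' theorem gives
$$\|da\|^2_{L^2}=-\langle *da',a'\rangle\le0.$$
Since $b_1(W)=0$, we get $a=du$. The function $u$ is harmonic and constant on the boundary, so $a=0$.

*Spinors.* The eta invariant of $D_0$ vanishes because its spectrum is symmetric. The signature eta invariant vanishes because $Y$ has an orientation-reversing isometry. By [APS], the operator $D_0^+$ with boundary condition $\phi\in\mathcal S_0^{>0}$ has complex index $k-h(0)$. By (4), the operator
$$\Phi\mapsto(D_0^+\Phi,\ \Pi\phi)$$
then has complex index $k+N$. This number is even, since the operator is quaternionic.

Take $\Lambda$ large enough that $k+N\ge2p$, and set
$$E=\mathbb H^{(k+N)/2-p}\oplus\tilde{\mathbb R}^{\,r}.$$
Then $\dim E=2N+2k-4p+r\ge2N+g$. Let $\mu$ and $\Psi$ be given by Proposition 4. They do not depend on $T$.

Put
$$\mathcal Y=L^2_4(W_T;i\Lambda^+\oplus S^-)\oplus\operatorname{im}\Pi\oplus E.$$
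On the subset of $\mathcal X$ where $b\in B$, define the $G$-map
$$\mathcal F(a,\Phi)=\big(d^+a-\tau^+(\Phi),\ D_a^+\Phi,\ P_b\phi,\ \Psi(b,\phi)\big)\in\mathcal Y .$$
Write $\mathcal F=\ell+c$, where $\ell(a,\Phi)=(d^+a,D_0^+\Phi,\Pi\phi,0)$. The map $c$ is continuous, sends bounded sets to precompact sets, and vanishes when $\Phi=0$. The linear map $\ell$ is Fredholm, with
$$\operatorname{ind}_G\ell=p\,\mathbb H-(b^+(W)+r)\,\tilde{\mathbb R}. \tag{5}$$

### 5.2 Compactness

The zeros of $\mathcal F$ are the solutions of (2) in $\mathcal X$ with $b\in B$ and $\phi\in\mathcal S_b^{\ge\mu}$. If such a solution has $\sup|\phi|\le\varepsilon$, then
$$\begin{aligned}2f(T)&=\langle*da',a'\rangle+\langle D_b\phi,\phi\rangle+\langle\rho(a')\phi,\phi\rangle\\&\ge\lambda_1\|a'\|_{L^2}^2+\mu\|\phi\|_{L^2}^2-\varepsilon\|a'\|_{L^2}\|\phi\|_{L^2},\end{aligned}$$
where $\lambda_1$ is the least positive eigenvalue of $*d$. We can therefore fix $\varepsilon\in(0,1]$ and $\delta>0$, independent of $T$, such that
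$$f(T)\ge\delta\big(\|a'\|_{L^2}^2+\|\phi\|_{L^2}^2\big). \tag{6}$$

**Lemma 5.** *For each sufficiently large $T$, the zeros of $\mathcal F$ with $\sup|\phi|\le\varepsilon$ form a bounded subset of $\mathcal X$. They all satisfy $|b|<R$ and $\sup|\phi|<\varepsilon$.*

*Proof.* By (6), Lemma 2 applies. It gives $|b|<R$, $\sup|\Phi|\le M$, and
$$\|a'\|_{L^2}^2+\|\phi\|_{L^2}^2+f(T-2)\le CT^{-3/4}. \tag{7}$$

Write $\|\cdot\|_l$ for the $L^2_l$ norm. For $1\le l\le5$ we have the elliptic boundary estimates
$$\begin{aligned}\|a\|_l&\le C\big(\|d^*a\|_{l-1}+\|d^+a\|_{l-1}+\|a\|_0\big),\\ \|\Phi\|_l&\le C\big(\|D_0^+\Phi\|_{l-1}+\|\Phi\|_0\big);\end{aligned} \tag{8}$$
see [KM, §17] and [Kh, §3]. The first holds for all forms with boundary value in $\mathcal H\oplus\mathcal V^+$. The second holds whenever $P_b\phi=0$, uniformly in $b\in B$. Indeed, in that case $\Pi\phi=(\Pi-P_b)\phi$, and $\Pi-P_b$ has order $-1$, so the usual boundary term can be absorbed.

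*Bootstrapping.* Suppose a coclosed solution satisfies these boundary conditions, with $\|a\|_0$ and $\sup|\Phi|$ bounded. Then (2) and (8) bound $\|a\|_1$ and $\|\Phi\|_1$. This bounds $\|\tau^+(\Phi)\|_1$, and hence $\|a\|_2$. Next,
$$\|\rho(a)\Phi\|_1\le C+C\|a\|_{L^8}\|\nabla\Phi\|_{L^{8/3}}\le C+C\|\Phi\|_2^{1/2},$$
so (8) bounds $\|\Phi\|_2$. Since $L^2_2\cap L^\infty$ is an algebra, we get a bound on $\|a\|_3$. Sobolev multiplication now bounds all norms up to $L^2_5$.

*Boundedness for fixed $T$.* Since $d^+$ is injective on $\mathcal A$, we have $\|a\|_0\le C_T\|d^+a\|_0$. The right side is bounded because $|\Phi|\le M$. Bootstrapping proves the first assertion.

*A bound near the boundary, uniform in $T$.* Let $Z=[T-2,T]\times Y$. Among imaginary functions $u\in L^2_1(Z)$ vanishing on $\{T\}\times Y$, choose the one that minimizes $\|a+du\|_{L^2(Z)}$.

One competitor puts $a$ in temporal gauge. In that gauge $\|\partial_ta\|^2_{L^2(Z)}\le f(T-2)$, and the value at $t=T$ is $b+a'$. By (7), the minimum is bounded independently of $T$.

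The minimizer is harmonic, and hence smooth on $(T-2,T]\times Y$. The gauge-transformed solution is coclosed and has the same boundary value $(b+a',\phi)$. Repeat the bootstrapping with nested cutoff functions of $t$ that equal $1$ near $t=T$. These preserve the boundary conditions, and the constants depend only on the fixed cylinder $Z$.

It follows that $\phi$ is bounded in $L^2_{9/2}(Y)$ independently of $T$. By (7) and interpolation, $\sup|\phi|\to0$ uniformly as $T\to\infty$. $\square$

### 5.3 Finite-dimensional approximation

Fix $T$ as in Lemma 5. For large $R'$, the map $\mathcal F$ has no zero on the boundary of
$$\Omega=\{(a,\Phi)\in\mathcal X:\ |b|<R,\ \ \sup|\phi|<\varepsilon,\ \ \|(a,\Phi)\|_5<R'\}.$$
This is a bounded, convex, $G$-invariant open neighbourhood of $0$. A linear Fredholm map plus a compact map is proper on closed bounded sets. So $\|\mathcal F\|\ge\eta$ on $\partial\Omega$ for some $\eta>0$.

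Choose a finite-dimensional subrepresentation $V\subset\mathcal Y$, with orthogonal projection $\pi_V$, such that
$$V+\operatorname{im}\ell=\mathcal Y,\qquad\|(1-\pi_V)c\|<\eta\ \text{ on }\overline\Omega.$$
Put $U=\ell^{-1}(V)$. Then $\ell+\pi_Vc$ maps $U\cap\partial\Omega$ into $V\setminus\{0\}$. Radial projection gives a $G$-map
$$S(U)\to S(V).$$

On the $U(1)$-fixed set we have $\Phi=0$ and $c=0$, so there the map is induced by the linear injection $d^+$. Both $U$ and $V$ are sums of copies of $\mathbb H$ and $\tilde{\mathbb R}$, and their difference is given by (5). Theorem F yields
$$b^+(W)+r\ge Q(p).$$
This proves Theorem C, and with it Theorems A and B. $\blacksquare$
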